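\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title{Sharp Asymptotics for the Time to Extinction in\\
Chemical Reaction Networks with Discrete State Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conservative reaction network can have a stable positive equilibrium when modeled by differential equations and still undergo an extinction event when modeled with a discrete state space. We determine how long this takes. We consider mass-action networks, in any dimension, in which the positive equilibrium attracts every non-extinct state and the extinct equilibrium is linearly unstable. We show that the extinction time in volume $V$ is asymptotically exponentially distributed, with mean asymptotic to $K V^{\alpha}(\log V)^{-\nu}e^{VI_*}$. Here $I_*$ is the large deviation barrier, $\alpha$ is rational and $\nu$ is an integer. We assume no reversibility, no knowledge of a stationary distribution, and no uniqueness or regularity of the optimal paths to extinction. When those paths are nondegenerate, $\alpha=-1/2$, $\nu=0$, and we give a formula for $K$. To our knowledge, earlier rigorous results of this precision were confined to one-dimensional or essentially reversible models.
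\end{abstract}

\section{Introduction}

A chemical reaction network may be modeled by differential equations for its concentrations or by a Markov chain for its molecular counts. In a large volume the two models agree over bounded time intervals \cite{EK}. Over longer times the chain may lose a species which the differential equations retain forever. A small example is
\begin{equation}\label{sirs}
X_1+X_2\xrightarrow{\ \kappa_1\ }2X_2,\qquad
X_2\xrightarrow{\ \kappa_2\ }X_3\xrightarrow{\ \kappa_3\ }X_1 ,
\end{equation}
which is also the SIRS model of epidemiology. If the total concentration exceeds $\kappa_2/\kappa_1$, every deterministic solution with $x_2>0$ tends to a positive equilibrium. In the discrete model the last molecule of $X_2$ disappears with probability one. Which prediction is observed depends on when this happens.

Much is known about \emph{whether} extinction occurs. Anderson, Enciso and Johnston \cite{AEJ} proved that it does for a class of networks with absolute concentration robustness, which includes \eqref{sirs}. Brijder \cite{Brijder} and Johnston, Anderson, Craciun and Brijder \cite{JACB} gave more general structural conditions, and Anderson and Cappelletti \cite{AC} showed that deterministic behavior alone does not decide the matter. In the other direction, weakly reversible networks were recently shown to be positive recurrent \cite{CC,Peng}. These criteria do not depend on the rate constants, and they do not give the time of extinction.

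That time is well understood for one-dimensional chains \cite{AD,CCM1}. In higher dimensions, Clancy \cite{Clancy} and Ball and Clancy \cite{BC} obtained sharp formulas for models with a reversibility structure, which makes the relevant invariant measure explicit. Without such structure, the rigorous results we know of give exponential bounds \cite{CCM2}, or the mean up to a factor $e^{o(V)}$ \cite{FW,KP}. The missing prefactor has been studied by formal WKB expansions; see \cite{DMRH,HG,KM} and the review \cite{AM}. The situation is similar for the crossing of a saddle point, where a formal formula for general irreversible diffusions is given in \cite{BR} and the proofs in \cite{LS,LM} use an explicit invariant measure.

In this paper, we determine the mean extinction time up to a factor $1+o(1)$ for irreversible networks of any dimension. Theorem \ref{main} gives its asymptotic form, under hypotheses which involve only the differential equations and a branching process at the extinct equilibrium. Theorem \ref{formula} identifies the constant in the nondegenerate case.

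The proof pairs two objects. One is an approximately stationary measure, which we need only near the positive equilibrium. The other is the exact probability of extinction before returning to that equilibrium, whose WKB expansion turns out to be regular up to the extinct boundary. The expansions themselves are those of the formal literature. We also borrow the contraction of paths toward an interior point from \cite{KP}, and our regularity argument for the cost of extinction follows the ideas of \cite{DD,CF}.

We use the following notation:
\begin{itemize}
\item $x^y=\prod_i x_i^{y_i}$ and $|y|=\sum_i y_i$ for $y\in\mathbb{Z}^m_{\ge0}$;
\item $f\sim g$ means that $f/g\to1$ as $V\to\infty$;
\item $c$ and $C$ are positive constants, independent of $V$, which may change from line to line;
\item a matrix is \emph{Hurwitz} if its eigenvalues have negative real parts;
\item $\det'$ is the product of the nonzero eigenvalues of a symmetric matrix.
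\end{itemize}

\section{Background}

\subsection{Chemical Reaction Networks}

\begin{definition}
A \textbf{chemical reaction network} (CRN) consists of species $X_1,\dots,X_m$ and finitely many reactions $y_k\to y_k'$, with $y_k,y_k'\in\mathbb{Z}^m_{\ge0}$ and rate constants $\kappa_k>0$. The reaction vectors $\xi_k=y_k'-y_k$ span the \textbf{stoichiometric subspace} $S$, of dimension $d$. The CRN is \textbf{conservative} if a vector with positive entries is orthogonal to $S$.
\end{definition}

The deterministic mass-action model is
\[
\dot x=F(x)=\sum_k\lambda_k(x)\xi_k,\qquad \lambda_k(x)=\kappa_kx^{y_k},
\]
and we write $\varphi_t$ for its flow. We fix a conservative CRN and a compatibility class $P=(\bar x+S)\cap\mathbb{R}^m_{\ge0}$, where $\bar x$ is positive. Thus $P$ is a compact polytope, and its relative interior $P^\circ$ consists of its positive points. Gradients, determinants and integrals refer to an arbitrary fixed inner product on $S$.

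\begin{definition}
A nonempty set $Z$ of species is a \textbf{siphon} if every reaction with a product in $Z$ has a reactant in $Z$. We put $n(x)=\sum_{i\in Z}x_i$ and call $D=\{x\in P\mid n(x)=0\}$ the \textbf{extinct face}.
\end{definition}

\subsection{Chemical Reaction Networks with Discrete State Spaces}

In volume $V$ we record the molecular counts divided by $V$. The resulting chain jumps from $x$ to $x+\xi_k/V$ at rate $V\lambda_k^V(x)$, where
\[
\lambda_k^V(x)=\kappa_k\prod_i\prod_{0\le j<y_{ki}}(x_i-j/V)
=\lambda_k(x)+V^{-1}\lambda_k^1(x)+O(V^{-2}).
\]
Its generator is $Lf(x)=V\sum_k\lambda_k^V(x)\,(f(x+\xi_k/V)-f(x))$. We always start the chain in $P$. Its \emph{states} are the points of $P$ in one coset of the lattice generated by the vectors $\xi_k/V$.

\begin{definition}
The \textbf{extinction time} $T$ is the first time at which the chain lies in $D$.
\end{definition}

The chain cannot leave $D$. From time $T$ on, no complex containing a species of $Z$ is ever charged, so $T$ is the time of an extinction event in the sense of \cite{JACB}.

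Near a point $x^0\in D$, the molecules of $Z$ evolve almost independently. Put $\beta_{ik}=\partial_i\lambda_k(x^0)$ if reaction $k$ has exactly one reactant molecule in $Z$ and this molecule is of species $i$. Put $\beta_{ik}=0$ otherwise. In the \emph{branching process at $x^0$}, a molecule of species $i\in Z$ is replaced at rate $\beta_{ik}$ by those products of reaction $k$ which lie in $Z$. Its mean matrix $M_{ji}=\sum_k\beta_{ik}\xi_{kj}$ is the $Z\times Z$ block of the Jacobian of $F$ at $x^0$.

\section{Main results}

\subsection{Metastable Classes}

\begin{definition}\label{meta}
The class $P$ is \textbf{metastable} for the siphon $Z$ if the following hold.
\begin{enumerate}
\item[(H1)] An equilibrium $x^*\in P^\circ$ attracts every point of $P\setminus D$, and the Jacobian of $F$ at $x^*$ is Hurwitz on $S$.
\item[(H2)] An equilibrium $x^0\in D$ attracts every point of $D$, and the restriction $J_0$ of the Jacobian at $x^0$ to $\{v\in S\mid v_i=0\text{ for } i\in Z\}$ is Hurwitz.
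\item[(H3)] The matrix $M$ is irreducible and has a positive eigenvalue. The branching process at $x^0$ dies out with positive probability from any single molecule.
\end{enumerate}
\end{definition}

Let $\xi_k^Z$ be the part of $\xi_k$ indexed by $Z$. By (H3) and the theory of branching processes \cite[Ch.~V]{AN}, the probabilities $q_i$ of dying out lie in $(0,1)$ and satisfy
\begin{equation}\label{q}
\sum_k\beta_{ik}\big(q^{\xi^Z_k}-1\big)=0,\qquad i\in Z.
\end{equation}

\subsection{Optimal Paths to Extinction}

Define
\[
H(x,p)=\sum_k\lambda_k(x)(e^{p\cdot\xi_k}-1),\qquad
\Lambda(x,v)=\sup_{p}\,\big(p\cdot v-H(x,p)\big)\ge0 .
\]
The \emph{action} of an absolutely continuous path $\gamma$ in $P^\circ$ is $I(\gamma)=\int\Lambda(\gamma,\dot\gamma)\,dt$. Solutions of $\dot x=F(x)$ have action zero. The cost of extinction from $x\in P^\circ$, and the barrier, are
\[
U(x)=\inf\{I(\gamma)\mid \gamma:[0,\infty)\to P^\circ,\ \gamma(0)=x,\ \gamma(t)\to x^0\},\qquad I_*=U(x^*).
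\]
The function $U$ need not be differentiable everywhere. The next result says that it is analytic where it matters. The proof is in Appendix \ref{appA}.

\begin{lemma}\label{geom}
Let $P$ be metastable.
\begin{enumerate}[(i)]
\item Near $x^*$ there is a real analytic function $W$ with $W(x^*)=0$, $D^2W(x^*)$ positive definite and $H(x,\nabla W)=0$. The point $x^*$ is a hyperbolic source of $b=H_p(x,\nabla W)$. For small $\rho>0$ we have $W+U\ge I_*$ on $\{W\le5\rho\}$, with equality somewhere on each level set.
\item Let $\cM=\{x\mid\rho\le W(x)\le4\rho,\ W(x)+U(x)=I_*\}$. There is a relatively open set $\Omega\subseteq P$, containing $\cM$ and $x^0$ but not $x^*$, on which $U$ extends to a real analytic function with $H(x,-\nabla U)=0$. The set $\Omega$ is forward invariant under $\tilde b=H_p(x,-\nabla U)$. The point $x^0$ is a hyperbolic sink of $\tilde b$ and attracts $\Omega$.
\end{enumerate}
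\end{lemma}

We fix such a $\rho$. The set $\cM$ consists of the points at which optimal paths to extinction cross a shell around $x^*$. To describe the prefactor, let $H^1$ be defined like $H$, with $\lambda_k^1$ in place of $\lambda_k$, and put
\begin{align*}
\omega&=\sum_ke^{\xi_k\cdot\nabla W}\big(\xi_k\cdot\nabla\lambda_k+\tfrac12\lambda_k\,\xi_k^TD^2W\xi_k\big)-H^1(x,\nabla W),\\
\tilde\omega&=H^1(x,-\nabla U)-\tfrac12\sum_k\lambda_ke^{-\xi_k\cdot\nabla U}\,\xi_k^TD^2U\xi_k .
\end{align*}
The two \emph{amplitudes} are
\[
a(x)=\exp\Big(-\int_{-\infty}^0\omega\,dt\Big),\qquad A(x)=\exp\Big(\int_0^\infty\tilde\omega\,dt\Big).
\]
The first integral is taken along the trajectory of $b$ through $x$, and the second along that of $\tilde b$. Both converge, because $\omega(x^*)=\tilde\omega(x^0)=0$, as we check in Appendix \ref{appB}.

\subsection{The Time to Extinction}

The following two results are proved in Appendix \ref{appB}.

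\begin{theorem}\label{main}
Consider a conservative mass-action CRN and a class $P$ which is metastable for a siphon $Z$. Then $I_*>0$, and there are a constant $K>0$, a rational number $\alpha\in[-d/2,-1/2]$ and an integer $\nu\in[0,d-1]$ with the following property. If $V\to\infty$ and the initial states $x_V\in P$ satisfy $\liminf n(x_V)>0$, then
\[
\EE T\sim K\,V^{\alpha}(\log V)^{-\nu}\,e^{VI_*},
\]
and $T/\EE T$ converges in distribution to an exponential variable of mean one.
\end{theorem}

The Hessian of $W+U$ has rank at most $d-1$ on $\cM$, since $W+U$ is minimal along optimal paths. We call the optimal paths \emph{nondegenerate} if the rank is $d-1$ throughout $\cM$. Geometrically, the graphs of $\nabla W$ and $-\nabla U$ then meet transversally within $\{H=0\}$.

\begin{theorem}\label{formula}
If in addition the optimal paths are nondegenerate, then $\alpha=-1/2$ and $\nu=0$. For any $s\in(\rho,4\rho)$,
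\[
\frac1K=\sqrt{\frac{\det D^2W(x^*)}{2\pi}}\ \sum_{x\in\cM,\ W(x)=s}\frac{a(x)\,A(x)\,|b(x)|}{\sqrt{\det'D^2(W+U)(x)}},
\]
and the sum is finite.
\end{theorem}

\subsection{Examples}

\begin{example}
We first test the formula on $X_1+X_2\to2X_2$, $X_2\to X_1$, with rate constants $R>1$ and $1$ and total concentration $1$. In the coordinate $x=x_2$ the rates are $\lambda_+=Rx(1-x)$ and $\lambda_-=x$, and $x^*=1-1/R$. Put $r=\lambda_-/\lambda_+$. For $x<x^*$ we find $W'=-U'=\log r$ and
\[
a=\frac{x^*}{\sqrt{\lambda_+\lambda_-}},\qquad A=\sqrt{Rr}\;\frac{1-1/R}{1-r},\qquad |b|=\lambda_+-\lambda_- .
\]
Since $W''(x^*)=R$, Theorem \ref{formula} gives
\[
\EE T\sim\sqrt{\frac{2\pi}{V}}\,\frac{R}{(R-1)^2}\,e^{V(\log R-1+1/R)} ,
\]
which is the formula of Andersson and Djehiche \cite{AD}.
\end{example}

\begin{example}
Consider \eqref{sirs} with total concentration $1$, $\kappa_1>\kappa_2$ and $Z=\{X_2\}$. On $D$ we have $\dot x_3=-\kappa_3x_3$, which gives (H2). The branching process has birth rate $\kappa_1$ and death rate $\kappa_2$, which gives (H3). In the coordinates $(x_2,x_3)$, the Jacobian at $x^*$ has negative trace and positive determinant, and global attraction is classical \cite{Hethcote}. Theorem \ref{main} therefore applies for all such rate constants. No jump of this chain has a reverse jump, so the chain is far from reversible.
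\end{example}

\begin{example}
The criterion of \cite{JACB} is shown there to be inconclusive for
\[
X_1\xrightarrow{\kappa_1}X_2,\qquad X_2+X_3\xrightarrow{\kappa_2}X_1+X_3,\qquad
X_3+X_4\underset{\kappa_4}{\overset{\kappa_3}{\rightleftarrows}}X_1+X_4 .
\]
Take $Z=\{X_1,X_3\}$, $x_4=1$ and $x_1+x_2+x_3=\sigma>\kappa_1\kappa_3/(\kappa_2\kappa_4)$. Then $D$ is a point. The matrix $M$ is irreducible with determinant $\kappa_1\kappa_3-\kappa_2\kappa_4\sigma<0$, and every molecule can die, so (H3) holds and $x^0$ repels within $P$. In the coordinates $(x_1,x_3)$ the divergence of $F$ is negative. The Jacobian at the only other equilibrium has determinant $(\kappa_3+\kappa_4)\kappa_2x_3^*>0$. The Poincar\'e--Bendixson theorem gives (H1), so Theorem \ref{main} applies.
\end{example}

\section{Conclusions and Future Work}

We have found the mean and the limiting distribution of the extinction time in every metastable class of a conservative mass-action CRN. Two directions remain open.
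\begin{enumerate}
\item We expect nondegeneracy to hold for generic rate constants. We have not proved this, nor have we verified it in the last two examples. Theorem \ref{main} does not require it.
\item Definition \ref{meta} excludes bistability, attracting cycles, and extinction which requires two scarce molecules to meet. Each of these needs a different local analysis. In larger models, such as the EnvZ-OmpR pathway studied in \cite{JACB}, the hypothesis which is hard to check is the deterministic statement (H1).
\end{enumerate}

\appendix

\section{Proof of Lemma \ref{geom}}\label{appA}

Let $B^*_\eta$ and $B^0_\eta$ be the open balls in $P$ of radius $\eta$ about $x^*$ and $x^0$. Since $\sum_k\lambda_k(x^*)\xi_k=0$, the $\xi_k$ positively span $S$. Hence, over $P^\circ$, both $H$ and $\Lambda$ are smooth, and strictly convex and superlinear in their second argument. For a smooth function $\Phi$ and a path $\gamma$ on $[0,t]$, the definition of $\Lambda$ gives
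\begin{equation}\label{young}
\Phi(\gamma(t))-\Phi(\gamma(0))\le I(\gamma)+\int_0^tH(\gamma,\nabla\Phi(\gamma)),
\end{equation}
with equality if $\dot\gamma=H_p(\gamma,\nabla\Phi)$. Also, if $\dot x=H_p(x,p(t))$ with $p$ bounded, then $\dot x_i\ge-Cx_i$. Such a motion preserves $P$ and $P^\circ$.

By (H3), for each $i\in Z$ some sum of reaction vectors has $Z$-part $-e_i$. We may therefore complete $z=(x_i)_{i\in Z}$ to affine coordinates $(z,\zeta)$ on $\bar x+S$, with $x^0=(0,0)$. Since $Z$ is a siphon, for every $k$,
\begin{equation}\label{kinds}
\lambda_k=\lambda_k^V=0\ \text{on }\{z=0\},\quad\text{or}\quad \xi_k\text{ is tangent to }\{z=0\}.
\end{equation}
We often use the fact that functions which are bounded in $C^1$ and vanish on $\{z=0\}$ are $O(n)$.

\step{Step 1: Two Lyapunov functions.}
For each $\eta>0$ there is a smooth function $\Psi$ with
\begin{equation}\label{Psi}
H(x,\nabla\Psi)\le-c\quad\text{on }P\setminus(B^*_\eta\cup B^0_\eta).
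\end{equation}
To construct it, let $f$ be smooth with $0\le f\le1$, equal to $1$ off the two balls and to $0$ near their centers. Every trajectory tends to $x^*$ or $x^0$. By compactness there is a $t_0$ with $t_0^{-1}\int_0^{t_0}f(\varphi_tx)\,dt\le1-c$ on $P$. The function $\int_0^{t_0}(1-t/t_0)f(\varphi_tx)\,dt$ then has derivative at most $-c$ along $F$ wherever $f=1$. A small multiple of it satisfies \eqref{Psi}. By \eqref{young}, paths of bounded action which avoid both balls have bounded duration.

Next, let $\ell>0$ be a left Perron vector of $M$. Along the flow in $P$, the quantity $\ell\cdot z$ decays at most exponentially, and near $x^0$ it grows exponentially. Trajectories in $D$ tend to $x^0$ uniformly. Hence there are $t_1$ and $\eta_0>0$ such that $n(\varphi_{t_1}x)\ge2n(x)$ whenever $n(x)\le\eta_0$. The function $h(x)=\int_0^{t_1}n(\varphi_tx)\,dt$ is smooth near $P$ and vanishes on $\{z=0\}$. It satisfies $h\ge cn$ on $P$, and $F\cdot\nabla h\ge n$ where $n\le\eta_0$. By \eqref{kinds}, for small $\varepsilon$ and large $V$,
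\begin{equation}\label{h}
H(x,-\varepsilon\nabla h)\le-\varepsilon n+C\varepsilon^2n\le0,\qquad Lh\ge n-Cn/V\ge n/2\qquad\text{where }n\le\eta_0 .
\end{equation}

\step{Step 2: $U$ near $x^0$.}
Let $G_i(p_z)=\sum_k\beta_{ik}(e^{p_z\cdot\xi_k^Z}-1)$, so that $G(0)=G(\log q)=0$ by \eqref{q}. Put $\tilde M_{ji}=\partial_jG_i(\log q)$ and $v=-\log q>0$. Like $M$, the matrix $\tilde M$ is irreducible with nonnegative off-diagonal entries. Convexity of $G$ gives $\tilde M^Tv\le0$. Equality in every component would force $v\cdot\xi^Z_k=0$ whenever $\beta_{ik}>0$. This would give $M^Tv=0$, contrary to (H3). By the Perron--Frobenius theorem, $\tilde M$ is Hurwitz.

Consider Hamilton's equations $\dot x=H_p$, $\dot p=-H_x$. By \eqref{kinds}, the set $\mathcal I=\{z=0,\ p_\zeta=0\}$ is invariant and $H$ vanishes on it. The point $x=x^0$, $(p_z,p_\zeta)=(\log q,0)$ is an equilibrium. In the variables $(z,p_\zeta,\zeta,p_z)$ the linearization is block lower triangular, with diagonal blocks
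\[
\tilde M,\qquad -J_0^T,\qquad J_0,\qquad -\tilde M^T .
\]
The equilibrium is thus hyperbolic. Reading the blocks in order shows that a vector of the stable subspace with $z=\zeta=0$ is zero.

The local stable manifold is analytic and Lagrangian, and it lies in $\{H=0\}$. It is therefore the graph of $-\nabla U_0$ for an analytic function $U_0$ with $U_0(x^0)=0$. It contains the stable manifold of the flow on $\mathcal I$, which is a graph over $\zeta$. Hence $U_0=0$ on $\{z=0\}$. The point $x^0$ is a hyperbolic sink of $H_p(x,-\nabla U_0)$, and following this field shows that $U\le U_0$ near $x^0$ in $P^\circ$.

For the reverse inequality, let $Q(\zeta)$ be a quadratic Lyapunov function for $J_0$. Choose $\varrho$, then $\eta_1\le\eta_0$, and then $\varepsilon$, so small that $U_0$ is defined on the box $\{Q\le2\varrho,\ n\le\eta_1\}$ and $H(x,\varepsilon\nabla Q)\le0$ on the part of the box where $Q\ge\varrho$. Consider a path which starts at $x$ near $x^0$ and converges to $x^0$. We apply \eqref{young} in three cases.
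\begin{itemize}
\item If the path stays in the box, its action is at least $U_0(x)$.
\item If it reaches $n=\eta_1$, its action after the last such time is at least $c\eta_1$, by \eqref{h}.
\item Otherwise it crosses from $Q=\varrho$ to $Q=2\varrho$, at a cost of at least $\varepsilon\varrho$.
\end{itemize}
Hence $U=U_0$ near $x^0$ in $P^\circ$. We fix a small, relatively open, forward invariant neighborhood $N_0$ of $x^0$ in $P$ on which this holds, and we extend $U$ to $N_0$ by $U_0$.

\step{Step 3: $U$ near $x^*$.}
The function $U$ is finite and locally Lipschitz on $P^\circ$, and $H(x,-\nabla U)\le0$ wherever it is differentiable. Following $F$ shows that $0\le U\le I_*$.

Let $J$ be the Jacobian at $x^*$, and put
\[
\Sigma=\int_0^\infty e^{tJ}H_{pp}(x^*,0)\,e^{tJ^T}dt .
\]
This matrix is positive definite. The equilibrium $(x^*,0)$ of Hamilton's equations is hyperbolic, with unstable subspace $\{(\Sigma p,p)\}$. Its local unstable manifold is the graph of $\nabla W$, where $D^2W(x^*)=\Sigma^{-1}$. Near $x^*$, the quantities $W$, $|\nabla W|^2$ and $|x-x^*|^2$ are comparable. Since $H(x,0)=H(x,\nabla W)=0$, strict convexity gives
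\begin{equation}\label{convex}
F\cdot\nabla W\le0,\qquad b\cdot\nabla W\ge cW,\qquad H(x,t\nabla W)\le-c\,t(1-t)W\quad(0\le t\le1).
\end{equation}
The trajectory of $b$ from $x^*$ to $x$ has action $W(x)$, so $I_*\le W(x)+U(x)$. By \eqref{young}, any path from $x^*$ spends action at least $s$ before it first reaches $\{W=s\}$. So equality is attained on each level set. This proves (i), and shows that $I_*\ge5\rho$.

\step{Step 4: Contraction.}
Let $x'\in P$, $0<\delta<1/2$ and $\theta x=(1-\delta)x+\delta x'$. Put $j=\max_k|y_k|$. For $x\in P$ we have $\lambda_k(\theta x)\ge(1-\delta)^j\lambda_k(x)$ and $|\lambda_k(\theta x)-\lambda_k(x)|\le C\delta$. Hence, for all $p$,
\begin{equation}\label{contract}
H(\theta x,p)\ge(1-\delta)^jH(x,p)-C\delta .
\end{equation}
Dually, $\Lambda(\theta x,(1-\delta)^jv)\le(1-\delta)^j\Lambda(x,v)+C\delta$. So if $\gamma$ has duration $t$, then the path $\theta\gamma$, slowed down by the factor $(1-\delta)^{j-1}$, has action at most $I(\gamma)+C\delta t$.

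\step{Step 5: Optimal covectors.}
Let $x\in P^\circ\setminus\{x^*\}$. Call $p$ \emph{optimal at $x$} if $H(x,p)=0$ and the solution $(\gamma,p(\cdot))$ of Hamilton's equations from $(x,p)$ satisfies
\begin{equation}\label{calib}
U(x)=I(\gamma|_{[0,t]})+U(\gamma(t))
\end{equation}
for small $t>0$.

Optimal covectors exist. Indeed, $U(x)$ is the infimum of action plus terminal value of $U$, over paths from $x$ to a small sphere about $x$. The durations of almost optimal paths are bounded above by Step 1 and below by superlinearity. Tonelli's existence and regularity theorems \cite{BGH} give a minimizer which solves Hamilton's equations, and $H=0$ because the duration is free. A concatenation of such minimizers is again a minimizer, and hence is smooth. So \eqref{calib} persists for as long as the solution exists in $P^\circ$.

Fix a small $t'>0$. Adding $(1-t/t')e$ to $\gamma|_{[0,t']}$ gives a smooth upper bound for $U(x+e)$. It is exact at $e=0$ and has gradient $-p$ there. In particular, $p=-\nabla U(x)$ if $U$ is differentiable at $x$.

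\step{Step 6: Optimal paths avoid the boundary.}
Let $x\in\cM$, and let $(\gamma,p(\cdot))$ start from an optimal covector at $x$. Translating $\gamma|_{[0,t]}$ by a small vector $e$ and using (i), we obtain
\begin{equation}\label{lower}
U(\gamma(t)+e)\ge I_*-W(x+e)-I(\gamma|_{[0,t]}+e),
\end{equation}
with equality at $e=0$. So $U$ lies between two smooth functions which touch at $\gamma(t)$. It is differentiable there, and $p(t)=-\nabla U(\gamma(t))$ is the only optimal covector at $\gamma(t)$.

Choose $\eta$ so small that $B^0_{2\eta}\subseteq N_0$ and $U>I_*-\rho$ on $B^*_{2\eta}$. Since $U(\gamma(t))\le I_*-\rho$, the path avoids $B^*_\eta$. By Step 1 it can stay outside $B^0_\eta$ only for a bounded time. We claim that during this time
\begin{equation}\label{twosided}
|U(\theta\gamma(t))-U(\gamma(t))|\le C\delta
\end{equation}
for small $\delta$, with $C$ independent of $t$ and $x'$.

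For the upper bound, stop an almost optimal path from $\gamma(t)$ when it reaches one of the two balls. Its duration is bounded, and $U$ is Lipschitz near both balls, so Step 4 applies. For the lower bound, apply Step 4 to $\gamma|_{[0,t]}$:
\[
I_*\le W(\theta x)+I(\gamma|_{[0,t]})+C\delta+U(\theta\gamma(t))\le I_*-U(\gamma(t))+C\delta+U(\theta\gamma(t)).
\]

Letting $\delta\to0$ in \eqref{twosided} gives $|p(t)\cdot(x'-\gamma(t))|\le C$ for all $x'\in P$. Thus $p(t)$ is bounded, and $\gamma$ stays in a compact subset of $P^\circ$. The solution therefore continues until $\gamma$ enters $N_0$, at some time $t_2$.

\step{Step 7: Analyticity.}
Let $t_*$ be the infimum of the times $t\in[0,t_2]$ such that $U$ is analytic near every point of $\gamma([t,t_2])$. We show that $U$ is analytic near $\gamma(t_*)$, which forces $t_*=0$.

Let $\Gamma_t$ be the image, under the Hamiltonian flow for time $t-t_2$, of a small piece of the graph of $-\nabla U$ over $\gamma(t_2)$. For $t\in(t_*,t_2]$, it agrees near $(\gamma(t),p(t))$ with the graph of $-\nabla U$. The upper bound of Step 5 and the lower bound \eqref{lower} show that $D^2U(\gamma(t))$ is bounded uniformly in $t$. Hence the tangent space of $\Gamma_{t_*}$ still projects isomorphically onto $S$. So $\Gamma_{t_*}$ is locally the graph of an analytic map $\pi$.

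Let $p'$ be optimal at a point $x'$ near $\gamma(t_*)$. Such covectors are bounded, since $H(x',p')=0$. Their limits as $x'\to\gamma(t_*)$ are optimal at $\gamma(t_*)$, and so equal $p(t_*)$. The solution from $(x',p')$ therefore follows $\gamma$ closely for time $t_2-t_*$. It is then in $N_0$, where its covector equals $-\nabla U$. Thus $(x',p')\in\Gamma_{t_*}$ and $p'=\pi(x')$. The Lipschitz function $U$ has gradient $-\pi$ almost everywhere near $\gamma(t_*)$, and so is analytic there.

Finally, consider the union of $N_0$ with the set of points of $P^\circ$ near which $U$ is analytic. Let $\Omega$ consist of the points whose $\tilde b$-trajectory stays in this union and enters $N_0$. This set is relatively open, and we have shown that it contains $\cM$. It does not contain $x^*$, where $U$ is maximal and $\tilde b$ would vanish. This proves (ii). \qed

\section{Proofs of Theorems \ref{main} and \ref{formula}}\label{appB}

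Throughout, $V$ is large. Let $o$ be a state nearest to $x^*$, and let $\tau$ be the hitting time of $\{o\}\cup D$. Put
\[
w(x)=\EE_x\tau,\qquad u(x)=\PP_x(\text{the chain hits $D$ before $o$}).
\]
Then $Lu=0$ off $\{o\}\cup D$, and
\begin{equation}\label{renewal}
\EE_xT=w(x)+(1-u(x))\,\EE_oT .
\end{equation}

\begin{lemma}\label{return}
We have $\max_x w(x)\le V^C$.
\end{lemma}

\begin{proof}
By \eqref{h}, $Lh\ge1/(2V)$ on $\{0<n\le\eta_0\}$, so the chain leaves this set in mean time $O(V)$. From $\{n\ge\eta_0\}$, hypothesis (H1) and the law of large numbers \cite[Ch.~11]{EK} bring it into $\{W\le\rho/2\}$ within a fixed time, with probability at least $1/2$.

On $\{W\le\rho\}$ put $R=V^2W$. Its jumps are $\Delta_k=V\xi_k\cdot\nabla W+O(1)$. Using \eqref{convex},
\[
|\Delta_k|\le C(1+\sqrt R),\qquad\sum_k\lambda_k^V\Delta_k\le C,\qquad\sum_k\lambda_k^V\Delta_k^2\ge cR-C .
\]
Choose $j$ large, and then $R_0$ large. Taylor's formula gives, for $R\ge R_0$,
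\[
LR^{-j}\ge VR^{-j}\Big(-\frac{Cj}{R}+\frac{j^2(cR-C)}{4R^2}\Big)\ge VR^{-j-1}.
\]
Hence the chain leaves $\{R\ge R_0,\ W\le\rho\}$ in mean time at most $V^C$. Starting from $W\le\rho/2$, optional stopping shows that it leaves into $\{R<R_0\}$ with probability at least $cV^{-2j}$.

The $\xi_k$ satisfy a linear relation with positive integer coefficients, so they generate their lattice as a monoid. From $\{R<R_0\}$, a bounded number of prescribed jumps therefore leads to $o$, and these occur with probability at least $c$.

Together these stages form a trial with mean duration at most $V^C$ and success probability at least $V^{-C}$. Repeating the trial proves the lemma.
\end{proof}

\begin{lemma}\label{crude}
We have $u\le e^{-V(U-o(1))}$, uniformly on compact subsets of $P^\circ\cup\Omega$.
\end{lemma}

\begin{proof}
Fix a small $\eta$, take $\Psi$ from \eqref{Psi}, and define $\theta$ with $x'=x^*$. The set $\theta P$ is compact in $P^\circ$. Since $H$ is convex in $p$, mollifying $U$ gives a smooth $\hat U$ with $|\hat U-U|\le\delta$ and $H(x,-\nabla\hat U)\le\delta$ on $\theta P$. Put
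\[
\Phi=(1-\sqrt\delta)\,(1-\delta)^{-1}\,\hat U\circ\theta-\sqrt\delta\,\Psi .
\]
By \eqref{contract} and convexity, $H(x,-\nabla\Phi)\le C\delta-c\sqrt\delta<0$ off the two balls, provided $\delta$ is small. Hence $Le^{-V\Phi}\le0$ there for large $V$.

As $\delta\to0$, $\Phi-U\circ\theta\to0$ uniformly. For small $\delta$ we therefore have $\Phi\ge I_*-C\eta$ on $B^*_{2\eta}$ and $\Phi\le C\eta$ on $B^0_\eta$, with $C$ independent of $\eta$. The latter bound also holds on $D$, because the flow carries $\theta D$ into $B^0_\eta$ at no cost.

Let $v(x)$ be the probability of reaching $D\cup B^0_\eta$ before $B^*_\eta$. Optional stopping gives $v\le e^{-V(\Phi-C\eta)}$. If the chain hits $D$ before $o$, then either it avoids $B^*_\eta$ until time $T$, or it makes a last jump out of $B^*_\eta$. By Lemma \ref{return}, the expected number of jumps before $\tau$ is at most $V^C$. Thus
\[
u(x)\le e^{-V(\Phi(x)-C\eta)}+V^Ce^{-V(I_*-C\eta)} .
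\]
Since $U\le I_*$, and $U\circ\theta\to U$ uniformly on the given compact set, the lemma follows on letting $\delta\to0$ and then $\eta\to0$.
\end{proof}

\begin{lemma}\label{sharp}
We have $u=Ae^{-VU}(1+O(1/V))$, uniformly on compact subsets of $\Omega$.
\end{lemma}

\begin{proof}
For smooth $f$, Taylor's formula and $H(x,-\nabla U)=0$ give
\[
L(fe^{-VU})=e^{-VU}\big(\tilde b\cdot\nabla f+\tilde\omega f+V^{-1}r_V\big),
\]
where $r_V$ is locally bounded in $C^1$, uniformly in $V$. Recall that $\Omega\cap D\subseteq N_0$, and that $U=0$ on $\{z=0\}$ near $x^0$. By \eqref{kinds}, $\tilde\omega$ vanishes on this set and $\tilde b$ is tangent to it. If $f$ is constant on it, then $r_V$ vanishes there too, and so $r_V=O(n)$.

For a smooth $f$ with $f(x^0)=0$, write $\mathcal Kf$ for its integral along the forward trajectory of $\tilde b$. Since $x^0$ is a hyperbolic sink, $\mathcal Kf$ is smooth, and $\tilde b\cdot\nabla\mathcal Kf=-f$. In particular, $A=\exp\mathcal K\tilde\omega$ is smooth and equals $1$ on $\{z=0\}$. Put $g=Ae^{-VU}$ and $G_1=g\,\mathcal Kn\ge0$. On compact subsets of $\Omega$,
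\begin{equation}\label{G1}
|Lg|\le Cng/V,\qquad LG_1\le-ng/2 .
\end{equation}

Let $E_0\subset\Omega$ be compact. Let $E_1$ be the union of its forward orbit with $x^0$, and let $E\subset\Omega$ be a compact neighborhood of $E_1$ in $P$. The states reached in one jump from $E$ lie in a fixed compact subset of $\Omega$. Choose a smooth $f_1\ge0$ which vanishes exactly on $E_1$, and put
\[
\psi=\mathcal K\big(f_1+\varepsilon_1|x-x^0|^2\big).
\]
There is a $\beta>0$ such that $\psi\ge3\beta$ at all states by which the chain can leave $E$. For small $\varepsilon_1$ we also have $\psi\le\beta$ on $E_0$.

On $E$ we have $\psi+|\nabla\psi|^2\le C|x-x^0|^2$. Hence, for small $\varepsilon$,
\[
H(x,-\nabla U+\varepsilon\nabla\psi)\le\varepsilon\,\tilde b\cdot\nabla\psi+C\varepsilon^2|\nabla\psi|^2\le-c|x-x^0|^2 .
\]
The function $G_2=e^{-V(U-\varepsilon\psi)}$ thus satisfies $LG_2\le(C-cV|x-x^0|^2)G_2$. The right side is positive only where $V\psi$ is bounded, so $LG_2\le Cg$ on $E$.

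Now put
\[
G=C_1V^{-1}G_1+e^{-2\varepsilon\beta V}G_2 ,
\]
with $C_1$ large. Since $n\ge1/V$ at states outside $D$, \eqref{G1} gives $LG\le-|Lg|=-|L(u-g)|$ on $E\setminus D$. Here we used that $o\notin E$. On $E\cap D$ we have $u=g=1$. At the states by which the chain leaves $E$, Lemma \ref{crude} gives $|u-g|\le e^{-V(U-\varepsilon\beta)}\le G$. The maximum principle yields $|u-g|\le G$ on $E$. Finally, $G=O(g/V)$ on $E_0$.
\end{proof}

\begin{lemma}\label{ball}
We have $u\le V^Ce^{V(W-I_*)}$ on $\{W\le4\rho\}$.
\end{lemma}

\begin{proof}
On the shell $\rho\le W\le4\rho$ we have $u\le Ce^{V(W-I_*)}$. This follows from Lemma \ref{sharp} near $\cM$, and from Lemma \ref{crude} elsewhere, where $W+U\ge I_*+c$.

On $\{W<\rho\}$ put $s=VW$ and $\phi=e^s(1+s)^{-j}$, with $j$ large. Where $s\ge2j$, the jumps of $\log\phi$ are $t\,\xi_k\cdot\nabla W+O(1/V)$, with $t=1-j/(1+s)\in[1/2,1]$. The error constant does not depend on $j$. By \eqref{convex},
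\[
L\phi/\phi\le VH(x,t\nabla W)+C\le C-cj\le0 .
\]
Where $s<2j$ we have $L\phi\le CV$. Stop the chain when it reaches $o$ or the shell. At that point $u\le CV^je^{-VI_*}\phi$. Dynkin's formula gives
\[
u(x)\le CV^je^{-VI_*}\big(\phi(x)+CVw(x)\big),
\]
and Lemma \ref{return} finishes the proof.
\end{proof}

We next construct an approximately stationary measure. Let $L^*$ be the adjoint of $L$ for the pairing $\langle\mu,f\rangle=\sum_x\mu(x)f(x)$ over states. Fix $\rho<s_1<s_2<4\rho$. Let $\chi=\chi_0(W)$, where $\chi_0=1$ below $s_1$, $\chi_0=0$ above $s_2$, and $-\chi_0'(s)$ is proportional to $\exp\big(-1/((s-s_1)(s_2-s))\big)$ in between.

\begin{lemma}\label{trial}
For every $N$ there is a function $\mu=\chi\,(a+O(1/V))\,e^{-VW}$ such that, uniformly on $\{W\le4\rho\}$,
\[
L^*\mu=e^{-VW}\Big[(1+o(1))\,a\,(-b\cdot\nabla\chi)+O(V^{-N})\Big].
\]
Outside this set, $L^*\mu=0$.
\end{lemma}

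\begin{proof}
For smooth $f$, the function $e^{VW}L^*(fe^{-VW})$ has an expansion in powers of $1/V$, with smooth coefficients and leading term $-b\cdot\nabla f-\omega f$.

Suppose that $f_V$ is a polynomial in $1/V$ with smooth coefficients, and that
\[
e^{VW}L^*(f_Ve^{-VW})=V^{-j}r+O(V^{-j-1}).
\]
Then $r(x^*)=0$. Indeed, $\langle L^*(\chi f_Ve^{-VW}),1\rangle=0$, and Laplace's method shows that this sum equals $V^{d/2-j}\,(c\,r(x^*)+o(1))$.

The choice $f_V=1$ gives $\omega(x^*)=0$. Thus $a$ is smooth, $a(x^*)=1$ and $b\cdot\nabla a+\omega a=0$. Now start from $f_V=a$. The leading error $V^{-j}r$ is removed by adding $V^{-j}a\int_{-\infty}^0(r/a)\,dt$, where the integral is along $b$. This function is smooth because $r(x^*)=0$. After finitely many steps we obtain $\mu_0=f_Ve^{-VW}$ with $L^*\mu_0=O(V^{-N})e^{-VW}$.

Put $\mu=\chi\mu_0$. Then
\[
L^*\mu(x)=\chi(x)L^*\mu_0(x)+V\sum_k(\lambda_k^V\mu_0)(x-\xi_k/V)\,\big(\chi(x-\xi_k/V)-\chi(x)\big).
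\]
Suppose first that $W\in[s_1+V^{-1/4},\,s_2-V^{-1/4}]$. There $|\chi_0''|\le CV^{1/2}|\chi_0'|$, so the last term is
\[
e^{-VW}\big(-a\,b\cdot\nabla\chi+O(V^{-1/2}|\chi_0'|)\big).
\]
By \eqref{convex}, $-b\cdot\nabla\chi\ge c|\chi_0'|$, so the error is relatively small. At all other points, $\chi_0'$ and the differences of $\chi$ are smaller than any power of $1/V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\chi_1\ge0$ be smooth, compactly supported in $\Omega\cap P^\circ$, and equal to $1$ near $\cM$. Define
\[
\mathcal J_V=\int\chi_1\,a\,A\,(-b\cdot\nabla\chi)\,e^{-V(W+U-I_*)}\,dx .
\]
The amplitude is nonnegative. By Lemma \ref{geom}(i), $\cM$ contains a point with $s_1<W<s_2$. The optimal path from that point has velocity $b\ne0$, and by \eqref{young} it remains in $\cM$ for a short time. The phase $W+U-I_*$ is at most $C$ times the squared distance to this arc. Hence
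\begin{equation}\label{Jbounds}
cV^{-(d-1)/2}\le\mathcal J_V\le C .
\end{equation}

Let $c_0V^d$ be the number of states per unit volume. Take $\mu$ from Lemma \ref{trial}, with $N$ large. We claim that
\begin{equation}\label{sums}
\langle L^*\mu,u\rangle\sim c_0V^d\,\mathcal J_V\,e^{-VI_*},\qquad
\langle\mu,1\rangle\sim c_0V^d\,\frac{(2\pi/V)^{d/2}}{\sqrt{\det D^2W(x^*)}} .
\end{equation}
The second relation is Laplace's method. For the first, Lemma \ref{ball} and \eqref{Jbounds} show that the term $O(V^{-N})$ of Lemma \ref{trial} is negligible. By Lemma \ref{crude}, so are the states away from $\cM$. Near $\cM$ we insert Lemma \ref{sharp}.

It remains to replace the sum by an integral. We may discard the points where $W+U-I_*>V^{-1/2}$, and those where $W$ is within $V^{-1/4}$ of $s_1$ or $s_2$. At the remaining points $\nabla(W+U)=O(V^{-1/4})$, because $W+U-I_*$ is smooth and nonnegative. The integrand therefore changes by a factor $1+o(1)$ across a lattice cell. This proves \eqref{sums}.

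In particular, $\mu(o)Lu(o)=\langle L^*\mu,u\rangle>0$, so $D$ can be reached from $o$. With Lemma \ref{return}, this shows that $f(x)=\EE_xT$ is finite. Pair the equation $Lf=-1$ with $\mu$, and use \eqref{renewal} and $\langle L^*\mu,1\rangle=0$. We obtain the exact identity
\[
\EE_oT\cdot\langle L^*\mu,u\rangle=\langle\mu,1\rangle+\langle L^*\mu,w\rangle .
\]
By Lemmas \ref{return} and \ref{trial}, the last term is $o(1)$ when $N$ is large. Therefore
\begin{equation}\label{master}
\EE_oT\sim\frac{(2\pi/V)^{d/2}}{\sqrt{\det D^2W(x^*)}}\;\frac{e^{VI_*}}{\mathcal J_V}.
\end{equation}

We now use the following consequence of resolution of singularities \cite[Ch.~7]{AGV}. Let $\Phi\ge0$ be real analytic on an open subset of $\mathbb{R}^d$, and let $f$ be smooth with compact support in that set. Then $\int fe^{-V\Phi}$ has an asymptotic expansion in terms $V^{-\lambda}(\log V)^{j}$, where $0\le j\le d-1$ and $\lambda$ runs through finitely many arithmetic progressions of nonnegative rationals.

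By Lemma \ref{geom}, this applies to $\mathcal J_V$. By \eqref{Jbounds}, the expansion has a nonzero term. Its leading term has a positive coefficient and satisfies $0\le\lambda\le(d-1)/2$. With \eqref{master}, this gives the stated form for $\EE_oT$, with $\alpha=\lambda-d/2$.

For the limit law, let $\sigma$ be the time of the first visit to $\{o\}\cup D$ after leaving $o$. Let $\mathcal E$ be the event that this visit is to $D$, and put $\varpi=\PP_o(\mathcal E)$. Wald's identity gives $\EE_oT=\EE_o\sigma/\varpi$. We have $c/V\le\EE_o\sigma\le V^C$, so $\varpi=e^{-VI_*+O(\log V)}$. Lemma \ref{return} and the Markov property give $\PP_o(\sigma>V^C)\le e^{-V^2}$ for a suitable $C$. Hence, for fixed $t>0$ and $s=t/\EE_oT$,
\[
\EE_oe^{-sT}=\frac{\EE_o[e^{-s\sigma};\mathcal E]}{\EE_o[1-e^{-s\sigma}]+\EE_o[e^{-s\sigma};\mathcal E]}
=\frac{\varpi(1+o(1))}{\varpi(t+1+o(1))}\longrightarrow\frac1{1+t}.
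\]

Finally, suppose that $\liminf n(x_V)>0$. By the law of large numbers, the chain reaches $\{W<\rho\}$ before $D$ with probability tending to one. Lemma \ref{ball} and $I_*\ge5\rho$ then give $u(x_V)\to0$. By \eqref{renewal} and Lemma \ref{return}, both conclusions carry over from $o$ to $x_V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Each point of $\cM$ lies on an arc of $\cM$ tangent to $b$. By the rank assumption and the implicit function theorem, $\cM$ coincides locally with this arc. Since $\cM$ is compact and $b\cdot\nabla W>0$, it is a finite union of arcs which cross the shell.

Let $k(s)$ be the sum in the statement of the theorem. Along each arc, the element of length is $|b|\,dt$, and $(b\cdot\nabla\chi)\,dt=d\chi$. Laplace's method in the $d-1$ normal directions gives
\[
\mathcal J_V\sim(2\pi/V)^{(d-1)/2}\int_{s_1}^{s_2}k(s)\,(-\chi_0'(s))\,ds .
\]
Substituting in \eqref{master} gives $\alpha=-1/2$ and $\nu=0$. It also gives the stated formula for $1/K$, with this average of $k$ in place of $k(s)$. The constant $K$ does not depend on $s_1$ and $s_2$, and $k$ is continuous. Shrinking $[s_1,s_2]$ to the point $s$ completes the proof.
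\end{proof}

\end{document}
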